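\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent{\em #1.}}

\begin{document}

\title{\bf Integer multicommodity flow\\ below the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The best known approximation ratio for maximum integer multicommodity flow in
undirected $n$-vertex networks is $O(\sqrt n)$, which matches the integrality gap of
the linear relaxation. We obtain the ratio $O(n^{1/2-\delta})$, for an absolute
constant $\delta>0$, both with arbitrary edge capacities and for vertex-disjoint paths.
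The main step is a randomized polynomial time algorithm which finds
$\Omega(\opt^\eps)$ disjoint paths in every graph.
\end{abstract}

\section{Introduction}

The maximum integer multicommodity flow problem asks how many indivisible units of
several commodities can be shipped through a network at the same time. An instance
consists of an undirected graph $G$ with $n$ vertices, integer edge capacities $u_e$,
and $l$ commodities. Commodity $k$ has terminals $s_k,t_k$ and an integer demand $d_k$.
Let ${\cal P}_k$ be the set of paths joining $s_k$ and $t_k$; we call these
{\em demand paths}. The problem is
$$\max\Big\{\sum_P x_P\ :\ x_P\in\mathbb{Z}_+\,,\ \ \sum_{P\ni e}x_P\le u_e\,,\ \
\sum_{P\in{\cal P}_k}x_P\le d_k\Big\}\ .$$
With unit capacities and demands this is the maximum edge-disjoint paths problem.
In the maximum {\em vertex-disjoint} paths problem one seeks as many demand paths as
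possible, no two sharing a vertex. We write $\opt$ for the optimal value.

Hemmecke, Onn and Weismantel \cite{HOW} used $n$-fold integer programming to solve
integer multicommodity flow problems exactly over every fixed network, and over
bipartite networks with a fixed number of suppliers and commodities. Over arbitrary
networks the problem is NP-hard, and the basic question is how much of the optimum can
be routed in polynomial time. The ratio $O(\sqrt n)$ is due to Kolliopoulos and Stein
\cite{KS} for vertex-disjoint paths, and to Chekuri, Khanna and Shepherd \cite{CKS} for
edge capacities. To our knowledge, neither bound has been improved since. The obstacle
is that the linear relaxation has integrality gap $\Omega(\sqrt n)$, even on planar
graphs \cite{GVY}.

For vertex-disjoint paths this obstacle was overcome on grids by Chuzhoy and Kim
\cite{CK}, and on planar graphs by Chuzhoy, Kim and Li \cite{CKL}, whose
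$\tilde O(n^{9/19})$-approximation is the closest earlier result. A polylogarithmic ratio
is attainable if every edge may be used twice \cite{CL}. Without such a relaxation, the
ratio $2^{\log^{1-\gamma}n}$ is unattainable for every $\gamma>0$, unless NP has
randomized quasi-polynomial time algorithms \cite{CKN}. On digraphs, even the ratio
$n^{1/2-\gamma}$ is NP-hard to achieve \cite{GKRSY}.

\medskip
We go below $\sqrt n$ on all undirected graphs, for both problems. First, we show that a
fixed power of the optimum can always be routed. Throughout, the running times are
polynomial and the randomized algorithms succeed with high probability.

\begin{theorem}\label{Root}
There are $\eps>0$ and a randomized polynomial time algorithm that finds
$\Omega(\opt^\eps)$ vertex-disjoint demand paths in any undirected graph.
\end{theorem}

This guarantee does not involve $n$, although deciding whether $\opt\ge q$ is W[1]-hard
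with parameter $q$ \cite{MW}. Combined with the greedy algorithm, it gives the following.

\begin{corollary}\label{Vertex}
There is $\delta>0$ such that the maximum vertex-disjoint paths problem has a randomized
polynomial time $O(n^{1/2-\delta})$-approximation.
\end{corollary}

Second, we treat edge capacities. Here the optimum can be far larger than $n$, and an
additional rounding argument is needed.

\begin{theorem}\label{Edge}
There is $\delta>0$ such that the maximum integer multicommodity flow problem, with
binary-encoded capacities and demands, has a randomized polynomial time
$O(n^{1/2-\delta})$-approximation.
\end{theorem}

The proof of Theorem \ref{Root} does not use the linear relaxation. It uses the
polynomial version of the graph minor structure theorem, due to Gorsky, Seweryn and
Wiederrecht \cite{GSW}, to reach a graph which is almost drawn on a surface. There we can
route many commodities if many terminals are far apart, or if the graph has a wide
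crosscap. Otherwise the terminals acquire a linear order, every large solution contains
a long chain in one of a few derived partial orders, and we can find and route part of
such a chain. The distinction between far apart and clustered terminals follows the
planar algorithm of \cite{CKL}.

Section 2 develops the routing machinery. Section 3 derives the three results above, and
Section 4 discusses what remains open.

\section{Routing through walls}

In this section ``disjoint'' means vertex-disjoint, $s_k=t_k$ is allowed, and $q$ is the
number of demand paths we wish to find. We write $N(B)$ for the set of vertices outside
$B$ with a neighbor in $B$.

\subsection{Background}

Two intervals on a line, or two pairs of points, {\em cross} if their ends alternate.
The following fact is standard; intervals may be single points.

\begin{lemma}\label{Pattern}
Among $m^3$ intervals, no two sharing an end, one can find $m$ that are pairwise
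disjoint, or pairwise nested, or pairwise crossing.
\end{lemma}

Indeed, either $m$ intervals are disjoint or $m^2$ have a common point, and in the second
case the Erd\H{o}s--Szekeres theorem applies.

A {\em wall of order $r$} is a subdivision of the $r\times r$ hexagonal grid. It is the
union of $r$ disjoint paths, its {\em rows}, and $r$ disjoint paths, its {\em columns}.
A row and a column meet in a path with at most two vertices of degree three. Consecutive
rows and equally many consecutive columns span a {\em subwall}. The {\em pegs} of a wall
are the left ends of its rows.

Given $j<r$ disjoint pairs of pegs, we join each pair by a {\em standard route}: out
along one row, along a private column among columns $2,\dots,j+1$, and back along the
other row. Closer pairs get earlier columns. The routes of two pairs are disjoint if the
pairs do not cross, and otherwise they cross exactly once.

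Let $W$ be a wall of order $r$ in $G$. For a set $X$ of fewer than $r$ vertices, all rows
and columns avoiding $X$ lie in one component of $G-X$, denoted by $\beta(X)$. A connected
subgraph which avoids $X$ and meets more than $|X|$ rows lies in $\beta(X)$. So every
subwall of order greater than $|X|$ defines the same $\beta(X)$. Also, $\beta(X)$ contains
a subwall of order $\lfloor(r-|X|)/(|X|+1)\rfloor$.

The next statement combines the algorithmic grid theorem with treewidth approximation.

\begin{theorem}[\cite{CC,FHL}]\label{Grid}
There are a polynomial $\omega$ and a randomized polynomial time algorithm that, given a
graph and $r$, finds a wall of order $r$ or a tree decomposition of width at most
$\omega(r)$.
\end{theorem}

\begin{definition}
For $a\ge1$, a graph is {\em $a$-almost embedded} if it is given as the union of a graph
$G_0$, drawn without crossings on a surface of Euler genus at most $a$, and at most $a$
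disjoint graphs called {\em vortices}, as follows. Each vortex has a closed disc, and
these discs are disjoint. The disc meets $G_0$ exactly in vertices $v_1,\dots,v_m$, in this
order on its boundary, and these are the vertices which the vortex shares with $G_0$.
The vortex has a path decomposition with bags $V_1,\dots,V_m$, where $v_j\in V_j$ and
$|V_j|\le a$.
\end{definition}

Joret and Wood bound the clique minors of such graphs by a polynomial in $a$. With
Kostochka's theorem this gives the following.

\begin{theorem}[\cite{JW,Kos}]\label{Sparse}
There is a polynomial $\lambda=\lambda(a)$ such that every simple minor of an $a$-almost
embedded graph has average degree at most $\lambda-1$.
\end{theorem}

We often use that a graph of average degree at most $\lambda-1$ has an independent set
with a $1/\lambda$ fraction of its vertices, which can be found greedily.

Our main tool is the local structure theorem of Robertson and Seymour, with the
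polynomial bounds and the algorithm of \cite{GSW}.

\begin{theorem}[\cite{GSW}]\label{Structure}
There are polynomials $a=a(h)$ and $r=r(h)$ and an algorithm that, given $h$, a graph $G$
and a wall of order $r$ in $G$, finds one of the following in time polynomial in $h$ and $|G|$.
\begin{enumerate}
\item A $K_h$ minor such that, for $|X|<h/2$, every branch set avoiding $X$ lies in $\beta(X)$.
\item A set $A$ with $|A|\le a$, and an $a$-almost embedded graph $G^+\supseteq G[V^+]$ on a
set $V^+\subseteq V(G)\setminus A$, such that for every component $K$ of $G-A-V^+$, the set
$N(K)\cap V^+$ is a clique of $G^+$, $|N(K)|<r$, and $K\ne\beta(N(K))$.
\end{enumerate}
\end{theorem}

The second outcome is a weaker form of the one in \cite{GSW}, where $G-A$ is decomposed
into cells with at most three attachments and vortices of bounded adhesion. To obtain
$G^+$, keep only the attachments of each cell, and only the adhesion sets and the boundary
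vertex of each vortex bag, and make these sets cliques. The last condition holds because
the decomposition is centered at the wall.

We also need a version of Gallai's theorem. Suppose some edges of a graph are declared
{\em odd}. A path or cycle is {\em odd} if it has an odd number of odd edges. An
{\em $S$-path} has distinct ends in $S$ and no other vertex in $S$.

\begin{theorem}[\cite{GGRSV,CCG}]\label{Odd}
Given $S$ and $m$, one can find in polynomial time either $m$ disjoint odd $S$-paths or a
set of fewer than $2m$ vertices meeting all odd $S$-paths.
\end{theorem}

Finally, we use three facts about a surface of Euler genus at most $a$, see \cite{MT,GRS}.
\begin{itemize}
\item[(S1)] A family of disjoint simple closed curves has at most $a$ one-sided members. Its
noncontractible two-sided members fall into at most $3a$ homotopy classes, and each class
consists of parallel curves in an annulus.
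\item[(S2)] The mod $2$ intersection form on closed curves has rank at most $a$. A curve has
product $1$ with itself exactly when it is one-sided.
\item[(S3)] In a wall drawn on the surface, all but $O(a)$ bricks bound discs which are faces
of the wall.
\end{itemize}

\subsection{Rank and linkage}

Fix a wall of order $r$ in $G$. The {\em rank} $\rho(U)$ of a vertex set $U$ is the least
size of a set $X$ with $U\cap\beta(X)=\emptyset$, or $r$ if there is none. A set $X$ attaining
the minimum is a {\em witness} for $U$. It is found by one minimum cut computation per
column. This is the rank function of a tangle \cite{RS10}, and we only use ranks below $r/2$.

Rank is monotone and satisfies $\rho(U)\le|U|$. It is also submodular. Indeed, let $X,X'$ be
witnesses for $U,U'$, and put $B=\beta(X)$ and $B'=\beta(X')$. Then
$$\rho(U\cup U')+\rho(U\cap U')\ \le\ |N(B\cap B')|+|N(B\cup B')|\ \le\ |X|+|X'|\ .$$
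Call $U$ {\em free} if $\rho(U)=|U|$. The {\em closure} $\cl(U)=\{v:\rho(U+v)=\rho(U)\}$ has
the same rank as $U$. A set of commodities is {\em free} if their terminals are distinct and
form a free set.

Our algorithms {\em record} certain sets $X$. A demand path is {\em deep} if it meets
$\beta(X)$ for every recorded $X$. A deep path which meets $U$ must meet every recorded
witness for $U$. Hence:
\begin{equation}\label{Few}
\text{if a witness for $U$ is recorded, at most $\rho(U)$ disjoint deep paths meet $U$.}
\end{equation}

\begin{lemma}\label{Extend}
Given a free set of $m$ commodities, with $r>8m+4$, we can record sets of size at most $4m+2$
in polynomial time so that the following holds. In any family of disjoint deep paths, all
but at most $4m$ belong to commodities that extend the given set to a free set of $m+1$
commodities.
\end{lemma}

\begin{proof}
Let $I$ be the set of the $j=2m$ terminals, and let $X_0$ be a witness for $\cl(I)$. Then
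$\beta(X_0)$ is the complement of $\cl(I)$, and every $v\in X_0$ has a neighbor $v'$ in
$\beta(X_0)$. Let $J=\cl(I\cup\{v':v\in X_0\})$, so $\rho(J)\le2j$. Record witnesses for $J$
and for all sets $\cl(I)+s_k+t_k$. By (\ref{Few}), it suffices to show that a deep path $P$
avoiding $J$, with ends $s,t$, has $\rho(I+s+t)=j+2$.

Suppose not. Then the recorded witness $X$ for $\cl(I)+s+t$ has $|X|\le j+1$. If some
$v\in X_0$ is not in $X$, then $v'\notin\beta(X)$. This gives
$\rho(I+v'+s)\le j+1=\rho(I+v')$, so $s\in J$, which is false. Thus $X_0\subseteq X$. Since
$X_0\subseteq J$, the path $P$ has at most one vertex in $X$. Both of its ends are outside
$\beta(X)$, so it avoids $\beta(X)$, a contradiction.
\end{proof}

Applying the lemma repeatedly, we either find a free set of $m$ commodities, or record sets
so that there are fewer than $4m$ disjoint deep paths.

\begin{lemma}\label{Reroute}
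Suppose we are given $p$ disjoint paths ending in a set $S$, and disjoint trees rooted in $S$.
In their union we can find, in polynomial time, $p$ disjoint paths with the same initial
vertices which end in $S$ and meet at most $p$ of the trees.
\end{lemma}

\begin{proof}
While some tree is met but no path ends at its root, take a used vertex of that tree nearest
to the root. Replace the rest of its path by the tree path to the root. The paths remain
disjoint. The number of used edges outside the trees, plus the number of paths not ending at
a root, decreases.
\end{proof}

The next lemma is a variant of results in \cite{MSW} and \cite{RS13}.

\begin{lemma}\label{Link}
Let $U$ be a free set of $p$ vertices. The following can be done in polynomial time.
\begin{enumerate}
\item If $r'\ge p$ and $r\ge(p^2+1)(r'+1)$, find a subwall $W'$ of order $r'$ and disjoint
paths from all vertices of $U$ to pegs of $W'$, which meet $W'$ only in their last vertices.
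\item Given a $K_h$ minor as in Theorem \ref{Structure} with $h\ge p^2+2p$, join any prescribed
disjoint pairs of vertices of $U$ by disjoint paths.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K_1,\dots,K_p$ be the first $p$ columns, or the first $p$ branch sets. The set
$U\setminus K_i$ is free, so Menger's theorem gives disjoint paths in $G-K_i$ from all its
vertices to $N(K_i)$. Call this {\em fan $i$}, and apply Lemma \ref{Reroute} to it with the
following trees.

In part 1 there is one tree for each row. It consists of the part of the row to the right of
$K_i$, with the interiors of the column segments leading from this part to the next row. The
fans meet trees of at most $p^2$ rows in total. Let $W'$ be spanned by $r'$ consecutive other
rows and the last $r'$ columns, and delete all vertices of $W'$ except the pegs. A set of
fewer than $p$ vertices misses some $K_i$, a connection from $U$ to $K_i$ (a path of fan $i$,
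or a vertex of $U\cap K_i$), and a row segment from $K_i$ to a peg. Menger's theorem gives
the paths.

In part 2 the trees span the other branch sets and are rooted in $N(K_i)$. Some $p$ branch
sets, different from the $K_i$, avoid all fans. Contract each of them. The same argument
links $U$ to the $p$ contracted vertices, and these are pairwise adjacent.
\end{proof}

\subsection{Probes}

A wall need not lie anywhere near an optimal solution. We now show that it nevertheless
suffices to handle one arbitrary wall at a time.

\begin{definition}
An {\em $(r,\kappa)$-probe} for $G$ is a procedure that, given any wall of order $r$ in $G$,
either finds $q$ disjoint demand paths, or records sets of size less than $r$ so that there
are fewer than $\kappa$ disjoint deep paths.
\end{definition}

\begin{theorem}\label{Probe}
There is a randomized algorithm that, given an $(r,\kappa)$-probe for $G$, uses polynomial
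time and polynomially many calls to the probe, and finds $q$ disjoint demand paths whenever
$\opt(G)$ exceeds a fixed polynomial in $q,r,\kappa$.
\end{theorem}

\begin{proof}
Let $r^+$ be a sufficiently large polynomial in $r$. Put $\tau=6\omega(r^+)+7$ and
$K=\max\{\kappa,\tau\}$. We stop if the probe ever returns $q$ paths. Call a subgraph
{\em live} if it contains a demand path. We describe below a routine which, given a live
induced subgraph $D$, ends with one of two outcomes:
\begin{itemize}
\item[(a)] the correct conclusion that $\opt(D)\le K$;
\item[(b)] a set $X$ with $|X|\le\tau$, a live component $D'$ of $D-X$, and a demand path in $D-D'$.
\end{itemize}
In case (a) we output one demand path of $D$. In case (b) we recurse on all live components of
$D-X$, and if there is only one, we add the path found in $D-D'$. By induction, if $j$ paths
are output for $D$ then $\opt(D)\le(2j-1)K$. This proves the theorem.

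The routine inspects $D-X$ for every set $X$ it encounters, and stops with (a) if no component
is live, or with (b) if possible. So we may assume that $D-X$ has a unique live component
$D_X$, and that every demand path of $D$ meets $D_X$. We may also assume $|V(D)|>\tau$.

We maintain a set $T$ of $\tau$ vertices, initially arbitrary. Call $X$ an {\em improvement} if
$|T\setminus D_X|>|X|$. In this case $T'=X\cup(T\cap D_X)$ is smaller than $T$. The component
$D_{T'}$ lies in $D_X$, so it avoids $T$ and lies in $D_T$. Replace $T$ by a $\tau$-set
containing $T'$ and a vertex of $D_{T'}$. Then $D_T$ shrinks, so this happens at most $n$ times.
It remains to find an improvement, or to reach (a), for a given $T$.

We maintain a spanning subgraph $D^*$ of $D$, initially $D$, such that for all
$T_1,T_2\subseteq T$ the maximum number of disjoint $T_1$--$T_2$ paths is the same in $D^*$ and
in $D$. (The idea of deleting edges to align a wall with $T$ is taken from \cite{KTW}.) Apply
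Theorem \ref{Grid} to $D^*$ and $r^+$.

\step{Case 1: a tree decomposition is found}
For some bag $X^*$, the set $T\setminus X^*$ splits into parts $T_1,T_2$ of size at most
$2\tau/3$ which $X^*$ separates in $D^*$. So at most $|X^*|$ vertices separate them in $D$.
Together with $T\cap X^*$, these form a set $X$ with
$|X|<\tau/3\le|T\setminus D_X|$, an improvement.

\step{Case 2: a wall is found, and $T$ has rank less than $2r$ in $D^*$}
Let $X$ be a witness and $B=\beta(X)$, both in $D^*$, and take a large subwall inside $B$.
The set $X$ is free in $D^*[X\cup B]$ with respect to this subwall, since a smaller witness
for $X$ would also serve for $T$. Lemma \ref{Link} links $X$ to the pegs of a subwall of order
$2r+2$. Delete from $D^*$ an edge of the last column of that subwall, and repeat.

The invariant is preserved. Given disjoint $T_1$--$T_2$ paths, their maximal nontrivial
subpaths in $D^*[X\cup B]$ lead from a set $X_1\subseteq X$ to a disjoint set $X_2\subseteq X$.
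Two disjoint equal-size sets of pegs have a noncrossing perfect matching between them. So
standard routes link $X_1$ to $X_2$ inside $B\cup X_1\cup X_2$, without the deleted edge.
Substituting this linkage gives the same number of disjoint $T_1$--$T_2$ paths, and possibly
some cycles.

\step{Case 3: a wall is found, and $T$ has rank at least $2r$ in $D^*$}
Run the probe on a subwall of order $r$. Let $X$ be the intersection of a recorded set with
$V(D)$, and let $B$ be the component of $D-X$ containing the rows which avoid $X$. Then
$|T\cap B|\ge2r-|X|>|X|$. If $B\ne D_X$ for some such $X$, we have an improvement. Otherwise
every demand path of $D$ is deep, and (a) holds.
\end{proof}

\subsection{Almost embedded graphs}

This subsection proves the following theorem.

\begin{theorem}\label{Surface}
Every $a$-almost embedded graph $G$ has a randomized polynomial time $(r,\kappa)$-probe, with
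$r$ and $\kappa$ polynomial in $a$ and $q$.
\end{theorem}

\noindent{\bf Shadows.}
Let $H$ be obtained from $G_0$ by adding, for each vortex, the cycle $v_1\dots v_m$ along the
boundary of its disc. The discs become the {\em marked faces} of $H$. The {\em shadow} of a
vortex vertex $v$ is the subpath $\{v_j:v\in V_j\}$ of this cycle. Every other vertex is its own
shadow. The shadow of a subgraph of $G$ consists of the shadows of its vertices and its edges
in $G_0$. Connected subgraphs have connected shadows, and a vertex of $H$ lies in the shadows of
at most $a$ vertices. Away from the closed marked faces, $G$ and $H$ coincide.

Making every bag a clique keeps $G$ almost embedded. So Theorem \ref{Sparse} gives:
\begin{equation}\label{Thin}
\begin{array}{c}
\text{the shadows of disjoint connected subgraphs of $G$}\\
\text{have an intersection graph of average degree at most $\lambda-1$.}
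\end{array}
\end{equation}
Choose in the shadow of each vertex a vertex called its {\em seat}. Map each edge of $G$ to a
walk in its shadow between the seats of its ends. This defines a map $\varphi$ from paths of
$G$ to walks of $H$.

Let $W$ be the given wall. Keep only the component of $H$ containing its shadow, and the
corresponding part of $G$. We record $\emptyset$, so no deep path is lost. By capping the faces,
we may assume that $H$ is drawn on a surface $\Sigma$ of Euler genus at most $a$, with all faces
open discs. Let $\Gamma$ be obtained from $H$ by placing a {\em face node} in each face and
joining it to all corners of that face. The rank of a subgraph of $\Gamma$ is the rank of the set
of vertices of $G$ whose shadows meet it. Each node contributes at most $a$ to the rank, and at
most $1$ if it is not on a marked face.

\medskip\noindent{\bf A flat wall.}
We will apply $\beta$ only to sets of size less than $\xi$. Here $\xi$ is a polynomial in $a,q$
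which can be read off from the proofs below, and it does not depend on the order of any wall.
All subwalls are taken of order at least $\xi$.

Replacing each vertex of $H$ by the vertices whose shadows contain it turns a tree decomposition
of the shadow of $W$ into one of $W$. So this shadow has treewidth $\Omega(r/a)$, and Theorem
\ref{Grid} finds a large wall in it. By (S3), all but $O(a)$ of its bricks bound disc faces of
this wall which contain no marked face. Take a subwall with only such bricks and remove its outer
layer. If $r$ is a large enough polynomial, we get a wall $W_0$ of any prescribed polynomial order,
drawn in a closed disc which avoids the closed marked faces. In particular $W_0\subseteq W$.

At most $2|X|^2$ vertices of degree three of $W$ lie outside $\beta(X)$. So if $W_0$ has order
greater than $2\xi^2+2$, it defines the same $\beta(X)$ as $W$ for $|X|<\xi$. From now on we use
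subwalls of $W_0$. A subwall is {\em guarded} if $W_0$ has $\xi$ further rows or columns on each
side of it. These form $\xi$ disjoint concentric cycles, its {\em guards}. A guard which avoids
$X$ lies in $\beta(X)$.

\medskip
The first of two lemmas deals with terminals that are far apart. With $c_0$ a large absolute
constant, put
$$p=(2q+2)^3,\qquad M=3p+q+16a,\qquad b=c_0\lambda p(a+p),$$
$$w=p(b+1),\qquad L=w+1,\qquad R=2L+1,\qquad \theta=5a(w+2R).$$

\begin{lemma}\label{Spokes}
In polynomial time we can find either $q$ disjoint demand paths, or a set $U_0$ of rank less than
$M$ and a rooted spanning forest of $\Gamma$ with at most $a+M$ components, with the following
property. For every commodity with both terminals outside $U_0$, the forest paths from their
seats to the roots have rank at most $5\theta$ each.
\end{lemma}

\begin{proof}
We maintain a free set $I$, initially empty, and a set of {\em centers} in $\Gamma$. The initial
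centers are the nodes of the marked faces and one arbitrary face node. Compute a shortest path
forest from the centers. The {\em spoke} of a terminal is the forest path from its seat to a center.

Suppose some commodity has both terminals outside $\cl(I)$, and one of them has a spoke of rank at
least $3\theta$. In round $i$, rename this terminal $s_i$ and the other one $t_i$. Let $Y_i$ and
$Y_i'$ be the shortest initial segments of the spoke with rank at least $w$ and at least $\theta$,
respectively. Then $\rho(Y_i')\le2\theta$, so the rest of the spoke has rank at least $\theta$.
Hence $Y_i'$ is at distance at least $\theta/a$ from the centers. Add $t_i$ to $I$, make all nodes
of $Y_i'$ centers, and repeat.

If the process stops before completing $M$ rounds, output $U_0=\cl(I)$ and the last forest together
with the paths $Y_i'$, each rooted at an end. So assume that $M$ rounds are completed. We will route
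$q$ of the chosen commodities.

\step{Step 1: balls}
Let $B_i$ be the subgraph of $\Gamma$ induced by the nodes within distance $R$ of $Y_i$. The
connected graphs $B_i\cup Y_i'$ are disjoint and avoid the closed marked faces. In particular
$s_i\in Y_i$ and $\rho(Y_i)=w$. Extend $Y_i$ to a spanning tree of $B_i$ by breadth-first search.
Every path in this tree, and every fundamental cycle, has rank at most $w+2R$.

At most $16a$ balls have a noncontractible fundamental cycle. Otherwise, by (S1), there are six
parallel such cycles $\gamma_1,\dots,\gamma_6$, in this order, from different balls
$B_1,\dots,B_6$. Let $X$ be a witness for $\gamma_1\cup\gamma_3\cup\gamma_4\cup\gamma_6$, so
$|X|<\theta$. The shadow of $\beta(X)$ is connected and avoids these four cycles. So it misses the
annulus between $\gamma_1,\gamma_3$ or the annulus between $\gamma_4,\gamma_6$. But these annuli
contain $Y_2'$ and $Y_5'$, which have rank at least $\theta$. This proves the claim, and we discard
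those balls. Every cycle in a remaining ball is null-homologous mod $2$.

Take $2M+1$ guarded subwalls whose outermost guards bound disjoint discs. A path of rank less than
$\xi$ cannot meet all guards of a subwall. So each ball meets the disc of at most one of these
subwalls. Let $W_1$ be one whose disc avoids all balls and all $t_i$. Let $W'$ be a guarded subwall
whose guards lie in $W_1$.

\step{Step 2: frontiers}
For $1\le j\le L$, let $D_{ij}$ be the union of the closed faces of $H$ whose face nodes are within
distance $2j$ of $Y_i$. Its interior is connected and contains $Y_i$, and it lies in the interior of
$D_{i,j+1}$ for $j<L$. All its nodes and edges belong to $B_i$. Let $F_{ij}$ be the complement of the
component of $\Sigma\setminus D_{ij}$ containing $W_1$, and let $C_{ij}$ be the frontier of $F_{ij}$.
The $C_{ij}$ are disjoint subgraphs of $G$, with all degrees even.

Each $C_{ij}$ is connected. Indeed, both the complement and the interior of $F_{ij}$ are connected.
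If $C_{ij}$ had two components, some closed curve would cross each of them exactly once. This is
impossible, since each component is null-homologous.

Next, the sets $F_{iL}$ are disjoint. Suppose first that $Y'_{i'}\subseteq F_{iL}$ with $i'\ne i$. A
curve from $Y'_{i'}$ to $W_1$ crosses $C_{iL}$ an odd number of times, and so it crosses some
fundamental cycle $\gamma$ of $B_i$ an odd number of times. As $\gamma$ is contractible, it separates
$Y'_{i'}$ from $W_1$. Then $\rho(Y'_{i'})\le\rho(\gamma)<\theta$, a contradiction. By connectedness,
$D_{i'L}$ is therefore outside $F_{iL}$, and likewise $D_{iL}$ is outside $F_{i'L}$. So the connected
set $F_{i'L}$ avoids $D_{iL}$ and lies outside $F_{iL}$.

Say that a vertex of $G$ is in $F_{ij}$ if its shadow is. A path of $G$ can enter or leave $F_{ij}$ only
through $C_{ij}$. Both $s_i$ and $t_i$ are connected to the wall. So if $t_i$ is in $F_{iL}$, then both
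can reach $C_{iL}$ inside $F_{iL}$, and $F_{iL}$ contains a demand path. If this happens $q$ times we are
done. Otherwise discard these indices. At least $3p$ remain, and each $t_i$ lies in at most one set
$F_{i'L}$. A digraph of outdegree at most one is $3$-colorable, so we can keep $p$ indices, say
$1,\dots,p$, such that no $t_i$ lies in any $F_{i'L}$.

\step{Step 3: a linkage}
Form a graph $G^\circ$ from $G$ as follows. Delete everything in the disc of $W'$ except the pegs. For
each $i$, replace the vertices in $F_{i1}$ by $b$ new vertices, each adjacent to all their outside
neighbors. We claim that the new vertices and the $t_i$, which number $w$ in total, can be joined to pegs
by disjoint paths.

Consider a set of fewer than $w$ vertices of $G^\circ$, and let $X$ be its part in $G$. If it omits a new
vertex of index $i$, choose $u\in Y_i\cap\beta(X)$. Otherwise $|X|<p$, and we choose $u$ to be some
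$t_i\in\beta(X)$. Take a path in $G-X$ from $u$ to its first vertex on a fixed guard of $W'$ which avoids
$X$. Continue along this guard and a row to a peg, avoiding $X$. If $u\in Y_i$, replace the part up to the
last vertex in $F_{i1}$ by the omitted new vertex. If the path still meets some $F_{i'1}$, choose $j\ge2$
with $C_{i'j}\cap X=\emptyset$, and replace the part between its first and last vertices on $C_{i'j}$ by a
path in $C_{i'j}$. The resulting walk lies in $G^\circ$ and avoids the given set. Menger's theorem proves
the claim.

We regard the $b$ paths of index $i$ as starting on $C_{i1}$. They are disjoint except for their first vertices.

\step{Step 4: bridges}
Fix $i$. By (\ref{Thin}), at least $b/\lambda$ of its paths have disjoint shadows, apart from the first
vertices. In each of these shadows choose a path of $H$ from $C_{i1}$ to the peg. Contract a spanning tree of
$C_{i1}$ to one point and the disc of $W'$ to another. The chosen paths become parallel edges of a
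two-vertex graph on $\Sigma$. By Euler's formula, all but $O(a)$ of its corners lie in faces which are discs
bounded by two edges. Exclude also the faces containing a marked face or some $F_{i'1}$ with $i'\ne i$, and the
face containing the corner between the last peg and the first. This excludes $O(a+p)$ corners in total.

By the choice of $b$, there are consecutive paths
$$Q_{-6p-5},\ \dots,\ Q_0,\ \dots,\ Q_{6p+5}$$
with no excluded face between them. They form a band, and their pegs are in monotone order. All but the two
extreme ones avoid the closed marked faces, so they are the original paths of $G$. Call $Q_{-2p},\dots,Q_{2p}$ the
{\em core}, and let $J_i$ be the interval of pegs that it spans. A core path of another index starts outside the band
and cannot enter it. Hence the intervals $J_i$ are disjoint.

Let $2\le j\le2p+1$. The path $Q_0$ leads from the interior of $F_{ij}$ to the outside. So an odd number of edge ends of
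$C_{ij}$ are attached to its left side. As all degrees in $C_{ij}$ are even, some trail in $C_{ij}$ leaves $Q_0$ on the
left and first returns to $Q_0$ on the right. Let $A_{ij}$ be this trail without its ends. It avoids both contracted
points, so it meets every path of the band other than $Q_0$.

Consider the union of the $2p$ disjoint graphs $A_{ij}$ and the paths $Q_{\pm1},\dots,Q_{\pm2p}$ without their first
vertices. Fewer than $2p$ vertices miss one $A_{ij}$ and one path on each side. So this union contains $2p$ disjoint paths
from pegs on one side of the peg $\sigma_i$ of $Q_0$ to pegs on the other side. Call them the {\em bridges} of $i$. Since
$C_{i1}$ is connected, $Q_0$ extends inside $F_{i1}$ to a {\em source path} from $s_i$ to $\sigma_i$, which avoids the bridges.

These objects are disjoint for different indices. It only remains to check that the core of $i$ avoids $A_{i'j}$ for
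$i'\ne i$. A vertex of $A_{i'j}$ is joined to $Y_{i'}$ by a path of $\Gamma$ in $F_{i'L}$ with at most $4p+4$ nodes. But
$Y_{i'}$ is outside the band of $i$, and such a path starting in the core would have to meet $4p+5$ further paths of the band.

\step{Step 5: routing}
The paths from the $t_i$ found in Step 3 avoid the source paths. Apply Lemma \ref{Reroute} to them, with the bridges as trees,
and discard the bridges they then meet. Every index keeps at least $p$ bridges. Let $\tau_i$ be the peg now reached by $t_i$.

Apply Lemma \ref{Pattern} to the pairs $\{\tau_i,\sigma_i\}$. If $q$ of them are noncrossing, standard routes finish the proof.
Otherwise $2q+2$ cross pairwise, and by symmetry $q+1$ of these have $\tau_i<\sigma_i$. Drop the first of them. We are left with
$q$ indices, say $1,\dots,q$, such that all $\tau_i$ precede the intervals $J_1<\dots<J_q$.

Give each commodity a {\em current peg}, initially $\tau_i$, and process $i=1,\dots,q$ in turn. At turn $i$, all current pegs
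precede $J_i$. Match the current peg of $i$ with $\sigma_i$, which completes commodity $i$. Match the current pegs lying between
these two, in nested fashion, with left ends of bridges of $i$. The right ends of those bridges become their new current pegs.
No matched pair encloses a current peg, so the whole matching is noncrossing. Its standard routes complete $q$ disjoint demand paths.
\end{proof}

The second lemma deals with crosscaps, in the spirit of Reed's treatment of odd cycles \cite{Ree}. Choose a local orientation of
$\Sigma$ at every vertex of $H$, coherently over the disc of $W_0$. Declare an edge of $G$ odd if its image under $\varphi$ does not
carry the orientation at one end to the orientation at the other. Edges in the disc are even, and a cycle is odd exactly when its image
is one-sided. By (\ref{Thin}) and (S1), $G$ has fewer than $\lambda(a+1)$ disjoint odd cycles.

\begin{lemma}\label{Balance}
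Let $m=\max\{4q,\lambda(a+1)\}$. In polynomial time we can find $q$ disjoint demand paths, or record sets so that there are fewer than
$4m^3$ disjoint deep paths, or find a set $Z$ with $|Z|\le7m^3$ such that $\beta(Z)$ has no odd cycle.
\end{lemma}

\begin{proof}
By Lemma \ref{Extend} we may assume that we have a free set of $m^3$ commodities. By Lemma \ref{Link}, link their terminals to the pegs
of a guarded subwall $W'$. Delete the other vertices of $W'$, and apply Theorem \ref{Odd} to the set of pegs, asking for $3m^3$ paths.

\step{Case 1: the odd paths are found}
Apply Lemma \ref{Reroute} to the terminal paths, with the odd paths as trees. At least $m^3$ odd paths are left untouched. No $m$ of them
have noncrossing pairs of ends, since standard routes would close these into disjoint odd cycles. So by Lemma \ref{Pattern}, $4q$ of them
cross pairwise. Likewise, either $q$ commodities have noncrossing pegs and we are done, or $4q$ commodities cross pairwise.

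Split each of the two crossing families into four consecutive groups of $q$. A group spans two intervals, one for its left ends and one for
its right ends. Each family has eight disjoint intervals, so at most $15$ pairs of intervals intersect. There are $16$ pairs of groups. So some
group of commodities and some group of odd paths span four disjoint intervals.

Match the two commodity intervals with the two other intervals without crossing, and join matched intervals by nested standard routes. Both
terminals of the $i$th commodity arrive at the $(q+1-i)$th odd path. This gives $q$ disjoint demand paths.

\step{Case 2: a set $X$ with $|X|<6m^3$ meets all the odd paths}
Let $C$ be a guard of $W'$ avoiding $X$, and let $O$ be an odd cycle of $G-X$. Suppose $G-X$ has two disjoint $O$--$C$ paths. With a suitable arc
of $O$, they form an odd path between two vertices of $C$, which contains an odd $V(C)$-path. That path lies outside the disc of $C$, since edges in
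the disc are even. Extend it along $C$ and along two rows avoiding $X$ to two pegs. We get an odd path which $X$ should have met.

So at most one vertex separates $O$ from $C$ in $G-X$, and adding it to $X$ removes $O$ from $\beta(X)$. Do this for each member of a maximal family
of disjoint odd cycles of $G-X$. The family has fewer than $m$ members, and the resulting set $Z$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Surface}]
Apply Lemmas \ref{Spokes} and \ref{Balance}. We may assume that they give $U_0$, a forest, and $Z$. Record $Z$ and a witness for $U_0$. Put
$G_Z=\beta(Z)$, and consider only commodities with both terminals in $G_Z$ and outside $U_0$.

Join the roots of the forest into a single tree by new edges, each drawn on a new handle. The new surface has Euler genus at most $g=3a+2M$. Let $S_k$
be the tree path between the seats of $s_k$ and $t_k$. It has rank at most $\theta'=10\theta+a(a+M)$. Record a witness for every $S_k$.

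Number the nodes in order of first appearance on a walk around the tree. The two seats of commodity $k$ then define an {\em interval}. Give $k$ the
{\em sign} $1$ if the closed curve $S_k+\varphi(P)$ is one-sided, and $0$ otherwise, where $P$ is an $s_k$--$t_k$ path in $G_Z$. The sign does not depend
on $P$, since $G_Z$ has no odd cycle.

\step{A parity constraint}
Consider more than $g+1$ commodities of the same sign $\sigma$, with demand paths $P_k$ in $G_Z$. Assume that:
\begin{itemize}
\item their intervals are pairwise disjoint or pairwise nested ($c=0$), or pairwise crossing ($c=1$);
\item the shadows of the $P_k$ are pairwise disjoint ($c'=0$), or any two meet only in one crossing of standard routes ($c'=1$);
\item the shadow of $P_k$ avoids $S_{k'}$ for $k\ne k'$.
\end{itemize}
Then
\begin{equation}\label{Parity}
\sigma\equiv c+c'\pmod 2\ .
\end{equation}
Indeed, $S_k$ and $S_{k'}$ lie in a disc around the tree, and neither contains an end of the other. So they cross exactly when their intervals do. The
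intersection matrix of the curves $S_k+\varphi(P_k)$ thus has $\sigma$ on the diagonal and $c+c'$ elsewhere. If these differ mod $2$, the matrix has
corank at most one, contradicting (S2).

\step{The algorithm}
We use the following partial orders. On the commodities of sign $0$, one order is ``lies entirely to the left of'' and another is ``is strictly nested
in''. For each half-integer $z$, we order the commodities of sign $1$ whose intervals contain $z$ by requiring both ends to increase strictly. Every chain
has $c=\sigma$. Conversely, every family as above with $c=\sigma$ is a chain in one of the orders.

Put $\Delta=2\lambda+6\theta'+1$, $m_0=\max\{q,(g+2)\Delta\}$ and $m_1=m_0^3$. We look for a chain of $m_1$ commodities which is free in $G_Z$, with respect
to a large subwall inside $G_Z$. For each order, process the commodities along a linear extension. For each $k$, store a free chain $I_k$ of at most $m_1$
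elements, all at most $k$. It is a largest such chain among $\emptyset$, $\{k\}$, and the sets $I_{k'}$ and $I_{k'}+k$ with $k'\prec k$. Apply Lemma
\ref{Extend} in $G_Z$ to $\emptyset$ and to each $I_k$, recording $Z\cup X$ in place of $X$.

\step{If a free chain of size $m_1$ is found}
Link its terminals in $G_Z$ to the pegs of a subwall, and apply Lemma \ref{Pattern} to the pairs of pegs. If $q$ pairs are noncrossing we are done. We show
that the alternative, $m_0$ pairwise crossing pairs, is impossible. Complete such pairs by standard routes to demand paths $P_k$.

The union of $P_k$ with its two rows and its column is connected, and a vertex lies in at most three of these unions. A union which avoids a witness $X$ for
$S_{k'}$ lies in $\beta(X)$. So $S_{k'}$ meets the shadows of at most $3\theta'$ paths $P_k$. Say that two commodities conflict if the tree path of one meets the
shadow of the other's path, or if the shadows of their paths to the pegs meet. By (\ref{Thin}), the conflict graph has average degree at most $\Delta-1$. So
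$g+2$ commodities have no conflicts. They have $c=\sigma$ and $c'=1$, contradicting (\ref{Parity}).

\step{If no such chain is found}
Put $m_2=2m_1^2$ and $\kappa=|Z|+M+2\Delta m_2^3$. Suppose there are $\kappa$ disjoint deep paths. By (\ref{Few}), at least $2\Delta m_2^3$ of them avoid $Z$ and
$U_0$, and these lie in $G_Z$. By (\ref{Few}) and (\ref{Thin}), a $1/\Delta$ fraction of these have disjoint shadows which avoid each other's tree paths. At least
half of those have the same sign. Lemma \ref{Pattern} selects $m_2$ of them to which (\ref{Parity}) applies with $c'=0$. So they form a chain in one of our orders.

Follow this chain upwards. If a free chain of size $j<m_1$ is stored at one of its elements, then by Lemma \ref{Extend} one of the next $4j+1$ elements extends it.
The same holds at the start, with $j=0$. As $\sum_{j<m_1}(4j+1)\le m_2$, the algorithm finds a free chain of size $m_1$, a contradiction. So there are fewer than
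$\kappa$ disjoint deep paths.
\end{proof}

\subsection{Generalization}

We now remove the assumption that the graph is almost embedded.

\begin{theorem}\label{General}
Every graph $G$ has a randomized polynomial time $(r,\kappa)$-probe, with $r$ and $\kappa$ polynomial in $q$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{Structure} with $h=4q^2+4q$. Suppose it returns a clique minor. By Lemma \ref{Extend}, we either make the number of disjoint deep paths less
than $4q$, or find a free set of $q$ commodities. In the second case Lemma \ref{Link} routes them.

Suppose it returns $A$ and $G^+$. Record $N(K)$ for every component $K$ of $G-A-V^+$. Then no deep path is contained in such a component. By Theorem \ref{Sparse}, we
can order $V^+$ so that each vertex has at most $\lambda$ later neighbors in $G^+$. In $G-A$, contract each $K$ into its earliest neighbor in $V^+$, or delete $K$ if it
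has none. Terminals move with their vertices, and commodities with a deleted terminal are dropped. The resulting graph $G'$ is a subgraph of $G^+$, so it is $a$-almost
embedded. Disjoint demand paths of $G'$ lift to disjoint demand paths of $G$.

We claim that if $G$ has $m$ disjoint deep paths avoiding $A$, then $\opt(G')=\Omega(m/\lambda^2)$. The traces of these paths on $V^+$ are nonempty, disjoint, and connected
in $G^+$. If the image of a path in $G'$ contains $v$, then its trace contains $v$ or a later neighbor of $v$. So if two images meet, the two traces are adjacent in $G^+$,
or both contain later neighbors of a vertex $v$ outside them. There are at most $\lambda m$ pairs of the first kind.

To count pairs of the second kind, keep each trace independently with probability $1/2$ and contract it. Every other vertex picks a random later neighbor, if it has one. It is
contracted into that neighbor if the neighbor lies in a kept trace, and is deleted otherwise. This gives a minor of $G^+$ with at most $m$ vertices, and so with at most
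$\lambda m$ edges. A given pair of the second kind becomes adjacent with probability at least $1/(8\lambda)$. So there are at most $8\lambda^2m$ such pairs. The intersection
graph of the images thus has average degree $O(\lambda^2)$, which proves the claim.

Run on $G'$ the algorithm given by Theorems \ref{Probe} and \ref{Surface}. If it finds $q$ paths, lift them. Otherwise $\opt(G')$ is bounded by a polynomial in $q$. By the
claim and $|A|\le a$, so is the number of disjoint deep paths.
\end{proof}

\section{Multicommodity flows}

\subsection{Vertex-disjoint paths}

\noindent{\bf Theorem \ref{Root}}
{\em There are $\eps>0$ and a randomized polynomial time algorithm that, given an undirected graph and terminal pairs, finds $\Omega(\opt^\eps)$ vertex-disjoint demand paths.}

\begin{proof}
Theorems \ref{Probe} and \ref{General} give $q$ disjoint demand paths whenever $\opt$ exceeds a fixed polynomial in $q$. Run this algorithm for $q=2,\dots,n$ and return the
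largest family found, or a single demand path if none is found.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Vertex}]
The greedy algorithm of \cite{KS} repeatedly selects a shortest demand path and deletes its vertices. Suppose it finds $j$ paths. For every $L$, an optimal path with at most $L$
vertices meets a greedy path with at most $L$ vertices. At most $n/L$ optimal paths are longer. So $\opt\le Lj+n/L$, and $L=2n/\opt$ gives $j\ge\opt^2/(4n)$. The better of this
solution and that of Theorem \ref{Root} has ratio
$$O\big(\min\{n/\opt,\ \opt^{1-\eps}\}\big)\ =\ O\big(n^{(1-\eps)/(2-\eps)}\big)\ ,$$
and the exponent is less than $1/2$.
\end{proof}

\subsection{Edge capacities}

The integrality gap $\Omega(\sqrt n)$ occurs when the fractional optimum is about $\sqrt n$. We show that the gap is polynomially smaller when the fractional optimum is
polynomially larger. We need two known results on graphs with unit capacities, in which parallel edges are allowed.

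\begin{lemma}[\cite{CKS}]\label{Hub}
Let $v$ be a vertex and $0\le y_k\le1$. Suppose all terminals can send flow to $v$ simultaneously, with $y_k$ units from each of $s_k$ and $t_k$. Then $\Omega(\sum_k y_k)$
distinct commodities can be routed on edge-disjoint paths in polynomial time.
\end{lemma}

\begin{lemma}[\cite{Kar}]\label{Sample}
Sample the edges of a graph with at most $n$ vertices independently, with arbitrary probabilities. Suppose every cut has expected size at least $C\log n$, for a large absolute
constant $C$. Then with probability at least $1-n^{-3}$, every cut has at least half its expected size.
\end{lemma}

In the next proof, the separation of weak and strong edges follows \cite{BK}. The random splitting of a highly connected graph was used for routing in \cite{RZ}.

\begin{lemma}\label{Round}
Consider an instance with unit capacities and demands, whose linear relaxation has value $\nu\ge\alpha^3\sqrt n$, where $1\le\alpha\le n^{1/6}$. A randomized polynomial time
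algorithm routes $\Omega\big(\alpha\nu/(\sqrt n\log^4n)\big)$ commodities.
\end{lemma}

\begin{proof}
Let $x$ be an optimal fractional solution supported on polynomially many paths. Put $L=\lceil\sqrt n/\alpha\rceil$, $K=\lceil\alpha^2\rceil$ and $\ell=\lceil C\log n\rceil$.
Suppose half of the flow is on paths with at most $L$ edges. Then a maximal edge-disjoint family of such paths, for distinct commodities, has at least $\nu/(2L+2)$ members,
which suffices. The same argument handles bounded $n$. So assume that $n$ is large and that half of the flow is on longer paths.

Repeatedly split the graph along cuts with fewer than $2K\ell$ edges, until every piece is $2K\ell$-edge-connected or a single vertex. Call the edges between pieces {\em weak}.
There are at most $2K\ell n$ of them. Let $\cal P$ be the set of flow paths with more than $L$ edges and at most $8K\ell n/\nu=O(\ell L)$ weak edges. These carry at least $\nu/4$
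units of flow.

Choose independent uniformly random vertices $v_1,\dots,v_K$. For each $i$, and each $P\in\cal P$ having $v_i$ among its first $L$ vertices, {\em select} $(P,i)$ independently
with probability $x_P/\ell^2$. The expected number of selections is $\Omega(\nu KL/(n\ell^2))$. Discard a selection $(P,i)$ if
\begin{itemize}
\item[(a)] a path selected for another index shares a weak edge or its commodity with $P$; or
\item[(b)] some edge of $P$ is used by selections of more than $\ell$ indices; or
\item[(c)] some edge of $P$, or its commodity, is used by more than $\ell$ selections of index $i$.
\end{itemize}
Different indices are independent, and each uses a given edge or commodity with probability at most $L/(n\ell^2)$. So, given that $(P,i)$ is selected, (a) has probability
$O(\ell L\cdot KL/(n\ell^2))=O(1/\ell)$. Given also $v_i$, each count in (b) and (c) is one plus a sum of independent indicators with mean at most $1$. By the Chernoff bound,
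(b) and (c) have probability $O(1/n)$. Thus $\Omega(\alpha\nu/(\sqrt n\,\ell^2))$ selections survive in expectation. Let ${\cal P}_i$ be the set of surviving paths of index $i$.

We now color edges with indices. A weak edge gets the unique index whose surviving paths use it, if there is one. Independently, every other edge gets color $i$ with probability
$1/(2K)$, increased by $1/(2\ell)$ if ${\cal P}_i$ uses it. By (b), these probabilities sum to at most $1$. Every cut of a piece has at least $\ell$ edges of color $i$ in expectation.
So with probability at least $1/2$, the conclusion of Lemma \ref{Sample} holds for all pieces and all colors.

In that event, by (c), the number of edges of color $i$ in any cut of $G$ is at least $1/(4\ell^2)$ times the number of times that paths of ${\cal P}_i$ cross it. All these paths
pass through $v_i$. By the max-flow min-cut theorem, both ends of all paths in ${\cal P}_i$ can simultaneously send $1/(4\ell^2)$ units each to $v_i$ on edges of color $i$. Lemma
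\ref{Hub} routes $\Omega(|{\cal P}_i|/\ell^2)$ commodities on these edges. By (a), different colors route different commodities. This gives the required number in expectation.
Since no solution exceeds $\nu$, polynomially many repetitions give it with high probability.
\end{proof}

\noindent{\bf Theorem \ref{Edge}}
{\em There are $\delta>0$ and a randomized algorithm that, given an undirected $n$-vertex graph, capacities $u_e$, terminals $s_k,t_k$ and demands $d_k$, finds an integer multicommodity
flow of value $\Omega(\opt/n^{1/2-\delta})$, in time polynomial in the binary-encoding length of the data.}

\begin{proof}
Solve the linear relaxation, with value $\nu$, and decompose the solution into polynomially many paths. If rounding all path values down leaves at least $\nu/2$, we are done. Otherwise
$\nu$ is polynomially bounded. Truncate the capacities and demands at $\lceil\nu\rceil$, and replace them by parallel unit edges and repeated unit commodities.

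Take $\eps\le1$ from Theorem \ref{Root} and put $\alpha=n^{\eps/6}$. If $\nu\ge\alpha^3\sqrt n$, Lemma \ref{Round} gives the ratio $O(n^{1/2-\eps/6}\log^4n)$. Otherwise
$\opt\le n^{(1+\eps)/2}$. Attach a private pendant edge to each terminal of each commodity, and take these edges as terminals in the line graph. Edge-disjoint demand paths of $G$ correspond
to vertex-disjoint demand paths of the line graph. So Theorem \ref{Root} gives the ratio $O(\opt^{1-\eps})=O(n^{(1-\eps^2)/2})$.
\end{proof}

\section{Discussion}

Together with \cite{GKRSY}, our results show that, unless NP has randomized polynomial time algorithms, integer multicommodity flow is polynomially easier to approximate on graphs than on
digraphs. The constants $\eps$ and $\delta$ are very small, since they inherit the exponents of Theorems \ref{Grid} and \ref{Structure}, and we have not tried to optimize them. It is essential
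that both theorems have polynomial bounds and that their running times are polynomial in the parameter, because we take $q$ to be a power of $n$.

A wide gap remains between the ratio $n^{1/2-\delta}$ and the almost polynomial hardness of \cite{CKN}. It would be interesting to determine the largest $\eps$ for which Theorem \ref{Root} holds,
and to find a proof that avoids the structure theorem. In the proof of Theorem \ref{Root}, randomness is used only to find walls. So a deterministic version of Theorem \ref{Grid} would make
Theorem \ref{Root} and Corollary \ref{Vertex} deterministic.

\end{document}
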